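# Linear-cost multigrid and cost-optimal adaptive FEM for semilinear elliptic PDEs with arbitrary monotone nonlinearity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider semilinear elliptic PDEs whose nonlinearity is a maximal monotone graph, with no assumption on growth or smoothness. Obstacle problems are included. We construct a multigrid cycle that halves the energy error in every dimension, independently of the mesh size and of the nonlinearity. For $N$ unknowns, it costs $\mathcal O(N)$ operations for obstacle problems and one logarithm more in general. We then prove that a lowest-order adaptive finite element method attains the optimal rates with respect to the total computational cost, with constants independent of the nonlinearity. For general nonlinearities, a logarithm remains at the maximal rate only.

## 1. Introduction

### 1.1. Adaptive FEM for semilinear PDEs and contributions

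The theory of adaptive finite element methods (AFEM) first measured rates against the number of unknowns; see [BDD04, Ste07, CKNS08, CFPP14]. In this sense, [BBI+22] proves optimal rates of a goal-oriented method for semilinear PDEs. It assumes a smooth monotone nonlinearity of polynomial growth and the exact solution of all discrete problems. Optimal rates with respect to the total cost were obtained later for semilinear PDEs in [BBI+23, BPS25]; see [FHMP26, BGLP26] for recent work on optimal cost. Such results require a solver that contracts uniformly in the mesh at linear cost. For semilinear PDEs, this solver is derived from local Lipschitz continuity. Growth and smoothness are therefore restricted, and the constants depend on the nonlinearity.

The basic example without Lipschitz continuity is the obstacle problem. For affine obstacles, optimal rates with respect to the number of unknowns are proved in [CH15]. Multigrid methods for this problem go back to [BC83, Man84, Kor94]; see the survey [GK09]. The global convergence bounds of [Tai03, BTW03, Bad14] deteriorate under refinement, polylogarithmically in $N$ for $d=2$ and like a power of $N$ for $d=3$. The two-level bounds of [Par24] are independent of the nonlinearity, but require the solution of a nonlinear coarse problem. For graph Laplacians, [CPW21] gives a randomized algorithm with polylogarithmic overhead. To our knowledge, no method was known to reduce the error of the discrete obstacle problem by a fixed factor in $\mathcal O(N)$ operations, even for the Laplacian on a square.

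The present work gives such a method, extends it to all monotone nonlinearities, and deduces cost-optimality of AFEM.

### 1.2. Model problem

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded polyhedral Lipschitz domain. We consider

$$
-\operatorname{div}(\boldsymbol A\nabla u)+b(u-\psi)\ni f\ \text{ in }\Omega,\qquad u=0\ \text{ on }\Gamma:=\partial\Omega, \tag{1}
$$

where $b=\partial B$ is the subdifferential of a convex function $B:\mathbb R\to[0,\infty]$. With $a(v,w):=\langle\boldsymbol A\nabla v,\nabla w\rangle$ and $|||v|||^2:=a(v,v)$, the solution minimizes

$$
J(v):=E(v)+\int_\Omega B(v-\psi)\,dx,\qquad E(v):=\tfrac12|||v|||^2-\langle f,v\rangle,
$$

over $H^1_0(\Omega)$. The indicator function of $[0,\infty)$ gives the obstacle problem $u\ge\psi$. For $\psi=0$, every maximal monotone graph with $0\in b(0)$ is admissible.

### 1.3. Solver and adaptive algorithm

The solver rests on a comparison of two exponents. Coarsening the mesh size by a factor $L$ reduces the number of unknowns by $L^d$. A nonlinear two-level method needs only $\mathcal O(L^{d-1})$ inexact coarse solves to halve the error. If the coarse problem has the same form as the fine one, recursion with large fixed $L$ therefore has linear cost.

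The ingredients have precursors. The splitting of the error is that of [Tai03, BTW03], and for obstacles our coarse problem is that of [Man84]. Repeated recursive calls are familiar from [AV89]. Recursion with compressed convex functions is used in [CPW21].

On adaptive meshes, we apply the nonlinearity to mean values over a coarser uniform mesh. This resembles the mixed method of [GSV17]. The resulting error is bounded independently of $B$ by means of Harnack's inequality.

### 1.4. Contributions

First, one multigrid cycle for the discrete obstacle problem satisfies

$$
\text{energy error after the cycle}\le\tfrac12\,\text{energy error before the cycle}
$$

and costs $\mathcal O(N)$ operations (Theorem 6). For arbitrary convex nodal terms, the same holds down to a prescribed tolerance, with one logarithm in the cost.

Second, if $u$ can be approximated at rate $s\le1/d$ by piecewise affine functions on bisection meshes, the adaptive algorithm achieves

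$$
|||u-v_j|||=\mathcal O(\mathrm{work}_j^{-s})
$$

(Theorem 7). This holds for all $s\le 1/d$ for obstacle problems, and for all $s<1/d$ for arbitrary $B$. No constant depends on $B$.

We treat lowest-order elements only, and do not remove the logarithm for general $B$ at $s=1/d$. The constants are large, and we make no claim about practical efficiency.

### 1.5. Outline

Section 2 states the assumptions and proves the consistency estimate. Section 3 contains the algorithms and the main results, which are proved in Section 4. Section 5 gives examples, including a goal functional.

### 1.6. General notation

We write $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ for the scalar product and norm of $L^2(\Omega)$, and $v_Q$ for the mean of $v$ over $Q$. Constants hidden in $\lesssim$ depend only on $\Omega$, $\boldsymbol A$, the initial mesh and, where stated, the parameters of the algorithms.

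We count as one operation each arithmetic operation, each evaluation of a given scalar convex function or of its proximal map, and each elementwise integral involving the data.

## 2. Model problem

### 2.1. Assumptions on the data

Let $\mathcal T_0$ be a conforming triangulation of $\Omega$ with the matching condition of [Ste08]. We assume the following.

- **(ELL)** $\boldsymbol A$ is symmetric and uniformly positive definite, and $\boldsymbol A|_T\in W^{1,\infty}(T)$ for all $T\in\mathcal T_0$.
- **(CVX)** $B:\mathbb R\to[0,\infty]$ is convex and lower semicontinuous, and it attains the value $0$.
- **(RHS)** $f\in L^2(\Omega)$ and $\psi\in H^1(\Omega)\cap L^\infty(\Omega)$, with $\operatorname{div}(\boldsymbol A\nabla\psi)\in L^2(\Omega)$ and $B(-\psi)=0$ on $\Gamma$.

Put $M:=\|f\|+\|\operatorname{div}(\boldsymbol A\nabla\psi)\|$ and $\tilde f:=f+\operatorname{div}(\boldsymbol A\nabla\psi)$. We exclude the trivial case $M=0$. Obstacle problems are singled out by the additional condition

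- **(BOX)** $B$ takes only the values $0$ and $\infty$.

### 2.2. Well-posedness

If $\pi$ is the projection of $\mathbb R$ onto $\{B=0\}$, then $\psi+\pi(-\psi)\in H^1_0(\Omega)$ has finite energy. Hence $J$ has a unique minimizer $u$. Every energy $\Phi$ below is the sum of $\frac12|||\cdot|||^2$ and a convex functional. Its minimizer $v^\star$ over a closed subspace therefore satisfies

$$
\tfrac12|||v-v^\star|||^2\le\Phi(v)-\Phi(v^\star)\quad\text{for all $v$ in that subspace.} \tag{2}
$$

We recall the classical bound [Bre71]

$$
\lambda:=f+\operatorname{div}(\boldsymbol A\nabla u)\in L^2(\Omega),\qquad\|\lambda\|\le M. \tag{3}
$$

If $B\in C^{1,1}$, then $\lambda=b(u-\psi)\in H^1_0(\Omega)$. Testing with $\lambda$ gives $0\le a(u-\psi,\lambda)=\langle\tilde f-\lambda,\lambda\rangle$, and (3) follows. In general, replace $B$ by its Moreau envelopes. These are in $C^{1,1}$, have the same zeros, and increase to $B$. Hence the minimal energies converge, the minimizers converge weakly, and (3) is preserved.

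### 2.3. Discretization of the nonlinearity

Let $\widehat{\mathcal T}_j$ result from $jd$ uniform bisections of $\mathcal T_0$. Its elements have diameter $\simeq h_j:=2^{-j}$. Let $\mathcal S_j\subset H^1_0(\Omega)$ be its space of continuous piecewise affine functions, and let $\mathcal N_j$ be its interior vertices. Set $\mathcal Q_0:=\emptyset$ and, for $j\geq 1$,

$$
\mathcal Q_j:=\{Q\in\widehat{\mathcal T}_j:\operatorname{dist}(Q,\Gamma)\ge2\operatorname{diam}Q\}.
$$

Define

$$
J_j(v):=E(v)+\sum_{Q\in\mathcal Q_j}|Q|\,B(v_Q-\psi_Q),\qquad
\delta_j(v):=J_j(v)-\min_{H^1_0(\Omega)}J_j,\qquad \varepsilon_j:=h_jM.
$$

Jensen's inequality and $B\ge0$ give $J_j\le J$.

By shape regularity, there is $r_0\in\mathbb N$ such that every $Q\in\widehat{\mathcal T}_j$ has a vertex of $\widehat{\mathcal T}_{j+r_0}$ in its interior. Let $\beta_Q\in\mathcal S_{j+r_0}$ be the corresponding hat function, scaled to have mean $1$ on $Q$. It is supported in $Q$, and

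$$
\Big|\Big|\Big|\sum_Qc_Q\beta_Q\Big|\Big|\Big|^2+h_j^{-2}\Big\|\sum_Qc_Q\beta_Q\Big\|^2\lesssim h_j^{-2}\sum_Q|Q|\,c_Q^2. \tag{4}
$$

Let $\mathsf B_jv$ be the minimizer of $J_j$ over $v+\operatorname{span}\{\beta_Q:Q\in\widehat{\mathcal T}_j\}$. Computing it takes at most one proximal evaluation of $B$ per cell.

### 2.4. Consistency estimate

**Proposition 1.** *Suppose (ELL), (CVX), and (RHS). Then*

$$
0\le J(u)-\min_{H^1_0(\Omega)}J_j\le C_{\rm con}\,\varepsilon_j^2\quad\text{for all }j\in\mathbb N_0,
$$

*where $C_{\rm con}>0$ depends only on $\Omega$, $\mathcal T_0$, and $\boldsymbol A$. In particular, $\delta_j(u)\lesssim\varepsilon_j^2$, and*

$$
|||u-v|||^2+|J(u)-J_j(v)|\lesssim\delta_j(v)+\varepsilon_j^2\quad\text{for all }v\in H^1_0(\Omega). \tag{5}
$$

*Proof.* The lower bound and the consequences follow from $J_j\le J$ and (2). For the upper bound, we may assume $B\in C^{1,1}$ by Section 2.2, since passing to a Moreau envelope decreases $J_j$. Both minima depend continuously on $f$, so we may also assume $\tilde f\in L^\infty(\Omega)$. Then $U:=u-\psi$ is bounded and continuous in $\Omega$, and both $\lambda=b(U)$ and $B(U)$ belong to $H^1_0(\Omega)$. Write $h=h_j$.

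*Step 1: an equation for $B(U)$.* Testing the equation for $U$ with $\lambda\varphi$ gives, for bounded $\varphi\in H^1_0(\Omega)$,

$$
a(B(U),\varphi)=-\int_\Omega\nu\varphi\,dx,\qquad\nu:=\boldsymbol A\nabla U\cdot\nabla\lambda-(\tilde f-\lambda)\lambda.
$$

The first term of $\nu$ is nonnegative and has integral $\langle\tilde f-\lambda,\lambda\rangle$. Hence

$$
\|\nu\|_{L^1(\Omega)}\lesssim M^2,\qquad-\nu\le\tilde f^2/4. \tag{6}
$$

*Step 2: reduction to two terms.* Let $\Sigma:=\Omega\setminus\bigcup\mathcal Q_j$. This set lies within distance $\lesssim h$ of $\Gamma$. For $v=u+e$, we have $E(v)-E(u)=\frac12|||e|||^2-\langle\lambda,e\rangle$. For $x\in Q$, convexity gives

$$
B(U_Q+e_Q)\ge B(U(x))+\lambda(x)\,(U_Q+e_Q-U(x)).
$$

Therefore

$$
J_j(v)-J(u)\ge\tfrac12|||e|||^2-\sum_{Q\in\mathcal Q_j}\int_Q\lambda(e-e_Q)-\int_\Sigma\lambda e-\int_\Sigma B(U)-\sum_{Q\in\mathcal Q_j}\int_Q\lambda(U-U_Q).
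$$

By the Poincaré and Friedrichs inequalities, the second and third terms are $\lesssim hM|||e|||$ in modulus. It remains to bound the last two terms by $Ch^2M^2$.

*Step 3: the boundary layer.* Let $W\in H^1_0(\Omega)$ solve $-\operatorname{div}(\boldsymbol A\nabla W)=1_\Sigma$. The maximum principle gives $W\ge0$ and $\|W\|_{L^\infty}=\sup_\Sigma W$. The boundary Hölder estimate [GT01, Theorem 8.27], on balls of radius $Rh$ centered on $\Gamma$, gives

$$
\sup_\Sigma W\lesssim R^{-\alpha}\big(\|W\|_{L^\infty}+R^2h^2\big)
$$

for some $\alpha>0$ and all large $R$. Fixing $R$ large, we obtain $\|W\|_{L^\infty}\lesssim h^2$. By (6),

$$
\int_\Sigma B(U)=a(B(U),W)=-\int_\Omega\nu W\lesssim h^2M^2.
$$

*Step 4: interior cells.* For $Q\in\mathcal Q_j$ and $y\in Q$, let

$$
\Psi_y(x):=B(U(x))-B(U(y))-\lambda(y)\,(U(x)-U(y))\ge0.
$$

Then $\int_Q\lambda(U-U_Q)=|Q|^{-1}\int_Q\int_Q\Psi_y(x)\,dx\,dy$.

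Let $Q^\ast\subset\Omega$ be a ball with center in $Q$ and radius $\frac32\operatorname{diam}Q$. Choose $V_1,V_2\in H^1_0(Q^\ast)$ such that $B(U)+V_1$ and $U+V_2$ are $\boldsymbol A$-harmonic in $Q^\ast$. Thus $V_1$ and $V_2$ solve the Dirichlet problems with right-hand sides $\nu$ and $\lambda-\tilde f$. Duality with the $L^\infty$-bound [GT01, Theorem 8.16] and the energy estimate give, respectively,

$$
\|V_1\|_{L^1(Q^\ast)}\lesssim h^2\|\nu\|_{L^1(Q^\ast)},\qquad\|V_2\|_{L^2(Q^\ast)}\lesssim h^2\|\lambda-\tilde f\|_{L^2(Q^\ast)}.
$$

The function $H_y:=\Psi_y+V_1-\lambda(y)V_2$ is $\boldsymbol A$-harmonic with nonnegative boundary values. Since $\Psi_y(y)=0$, Harnack's inequality [GT01, Corollary 8.21] yields

$$
H_y(x)\lesssim H_y(y)=V_1(y)-\lambda(y)V_2(y)\quad\text{for }x\in Q.
$$

Hence $\Psi_y(x)\lesssim|V_1(x)|+|V_1(y)|+|\lambda(y)|\,(|V_2(x)|+|V_2(y)|)$, and

$$
\int_Q\lambda(U-U_Q)\lesssim h^2\big(\|\nu\|_{L^1(Q^\ast)}+\|\lambda\|_{L^2(Q)}\|\lambda-\tilde f\|_{L^2(Q^\ast)}\big).
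$$

The balls $Q^\ast$ have bounded overlap. Summation, (3), and (6) finish the proof. ∎

The next lemma provides initial guesses when $j$ increases. Note that $J_{j+1}(v)$ may be infinite.

**Lemma 2.** *Under the assumptions of Proposition 1, $\delta_{j+1}(\mathsf B_{j+1}v)\lesssim\delta_j(v)+\varepsilon_j^2$ for all $v\in H^1_0(\Omega)$.*

*Proof.* Let $\Theta^2:=\delta_j(v)+\varepsilon_j^2$, $h:=h_j$, and $\gamma:=4C_{\rm con}h^2$. Let $\bar u$ minimize $J+\|\cdot-v\|^2/(2\gamma)$. Then $\bar u$ solves (1) with load $f+g$, where $g:=(v-\bar u)/\gamma$. Proposition 1 for this load gives

$$
J(\bar u)-\langle g,\bar u\rangle\le J_j(v)-\langle g,v\rangle+2C_{\rm con}h^2(M^2+\|g\|^2).
$$

We have $\langle g,v-\bar u\rangle=\gamma\|g\|^2$ and $J_j(v)\le J(u)+\delta_j(v)$. Therefore

$$
J(\bar u)-J(u)+h^2\|g\|^2\lesssim\Theta^2.
$$

With (2) and (5), this yields $|||v-\bar u|||+h^{-1}\|v-\bar u\|\lesssim\Theta$.

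The function $w:=v+\sum_{Q\in\widehat{\mathcal T}_{j+1}}(\bar u-v)_Q\beta_Q$ has the same cell means as $\bar u$. By (4), it also satisfies $|||w-\bar u|||+h^{-1}\|w-\bar u\|\lesssim\Theta$. Let $\bar\lambda$ be the multiplier (3) of $\bar u$, so that $\|\bar\lambda\|\le M+\|g\|$. Then

$$
J_{j+1}(w)-J_{j+1}(\bar u)=\tfrac12|||w-\bar u|||^2+\langle g-\bar\lambda,w-\bar u\rangle\lesssim\Theta^2.
$$

Finally, $J_{j+1}(\mathsf B_{j+1}v)\le J_{j+1}(w)$, and Proposition 1 gives $J_{j+1}(\bar u)\le J(\bar u)\le\min J_{j+1}+C\Theta^2$. ∎

## 3. Adaptive algorithm and main results

### 3.1. Mesh refinement

Let $\mathbb T$ be the set of conforming refinements of $\mathcal T_0$ by newest vertex bisection. For $\mathcal T\in\mathbb T$, let $\mathcal X_{\mathcal T}\subset H^1_0(\Omega)$ be the space of continuous piecewise affine functions. We use three known facts.

- **Overlay** [Ste07, CKNS08]. The coarsest common refinement satisfies $\#(\mathcal T\oplus\mathcal T')\le\#\mathcal T+\#\mathcal T'-\#\mathcal T_0$.
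- **Closure** [BDD04, Ste08]. In any sequence of refinements of $\mathcal T_0$, the number of elements added is $\lesssim$ the total number of elements marked.
- **Linear preconditioning** [CNX12]. There is a symmetric operator $\mathsf C:\mathcal X_{\mathcal T}^\ast\to\mathcal X_{\mathcal T}$, applicable in $\mathcal O(\#\mathcal T)$ operations, with $\ell(\mathsf C\ell)\simeq\|\ell\|_\ast^2$ for all $\ell\in\mathcal X_{\mathcal T}^\ast$. Here $\|\cdot\|_\ast$ is dual to $|||\cdot|||$.

### 3.2. Multigrid cycle

On $\mathcal S_k$, consider

$$
\Phi(v):=\tfrac12|||v|||^2-F(v)+\sum_{z\in\mathcal N_k}B_z(v(z)). \tag{7}
$$

Here $F$ is linear, and the $B_z:\mathbb R\to(-\infty,\infty]$ are arbitrary proper, convex, lower semicontinuous functions. We say that $\Phi$ is of *box type* if every $B_z$ is the indicator function of an interval. This is the standard discretization of an obstacle problem with arbitrary lower and upper obstacles.

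For $v$ with $\Phi(v)<\infty$, put $\rho:=F-a(v,\cdot)$ and $D_z(t):=B_z(v(z)+t)-B_z(v(z))$. Then

$$
\Phi(v+w)-\Phi(v)=\tfrac12|||w|||^2-\rho(w)+\sum_zD_z(w(z)). \tag{8}
$$

*Smoother.* Choose $\alpha_k\simeq h_k^{d-2}$ such that $|||w|||^2\le\|w\|_k^2:=\alpha_k\sum_zw(z)^2$ on $\mathcal S_k$. Let $\mathsf Sv:=v+w$, where $w$ minimizes the right-hand side of (8) with $|||w|||$ replaced by $\|w\|_k$. This takes one proximal evaluation per node. For box type, it is the damped projected Jacobi method.

*Coarse problem.* Fix $L=2^r$ with $r\in\mathbb N$, and set $\mathcal S_{k-r}:=\{0\}$ if $k<r$. For $y\in\mathcal N_{k-r}$ with hat function $\varphi_y$, let

$$
\widetilde D_y(t):=\sum_{z\in\mathcal N_k:\ \varphi_y(z)>0}\varphi_y(z)\,D_z(t). \tag{9}
$$

For box type, $\widetilde D_y$ is again the indicator function of an interval. We then set $\widehat D_y:=\widetilde D_y$ and $\varepsilon=\tau=0$.

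Otherwise, we tabulate $\widetilde D_y$. Let a tolerance $\varepsilon>0$ and a bound $\Lambda\ge\varepsilon^2$ for the energy error be given. Fix $C_{\rm inv}$ such that the nodal values of $w\in\mathcal S_k$, and the means of $w\in H^1_0(\Omega)$ over cells of $\widehat{\mathcal T}_k$, are bounded by $C_{\rm inv}h_k^{-d/2}|||w|||$. Put $\tau:=h_k\varepsilon$, and let $K\in\mathbb N_0$ be minimal with

$$
2^K\tau\ge C_{\rm inv}h_k^{-d/2}(2\Lambda)^{1/2}.
$$

Consider the knots $0,\pm\tau,\pm2\tau,\dots,\pm2^K\tau$. Let $\widehat D_y$ be the piecewise affine interpolant of $\widetilde D_y$ at those knots where $\widetilde D_y$ is finite, extended by $\infty$.

In both cases, $\widehat D_y\ge\widetilde D_y$ is convex and $\widehat D_y(0)=0$. The coarse functional

$$
\Phi_c(t):=\tfrac12|||t|||^2-\rho(t)+\sum_{y\in\mathcal N_{k-r}}\widehat D_y(t(y)),\qquad t\in\mathcal S_{k-r}, \tag{10}
$$

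has the form (7). Since $t(z)$ is a convex combination of the coarse nodal values, Jensen's inequality gives

$$
\Phi(v+t)-\Phi(v)\le\Phi_c(t). \tag{11}
$$

**Algorithm 3** ($\mathrm{MG}_k(\Phi,v,\varepsilon,\Lambda)$). Repeat steps (i)–(iii) $L^d/4$ times and return $v$.

- (i) Compute $v':=\mathsf S^{L^2}v$ by $L^2$ smoothing steps.
- (ii) Form $\Phi_c$ at $v$ and compute $t:=\mathrm{MG}_{k-r}(\Phi_c,0,L^{-d/2}\varepsilon,\Lambda)$. If $k<r$, set $t:=0$.
- (iii) Replace $v$ by $\frac12(v'+v+t)$.

### 3.3. Solver on adaptive meshes

Let $\mathcal T\in\mathbb T$ refine $\widehat{\mathcal T}_{j+r_0}$, and let $u_{\mathcal T}$ minimize $J_j$ over $\mathcal X_{\mathcal T}$. For $v\in\mathcal X_{\mathcal T}$ with $J_j(v)<\infty$, put $\rho:=\langle f,\cdot\rangle-a(v,\cdot)$ and

$$
D_Q(t):=|Q|\,[B(v_Q-\psi_Q+t)-B(v_Q-\psi_Q)],\qquad
\widetilde D_y:=\frac1{d+1}\sum_{Q\in\mathcal Q_j,\ y\in Q}D_Q\quad(y\in\mathcal N_j).
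$$

Fix $C_F$ with $E\ge-C_F\|f\|^2$, and set $\Lambda:=J_j(v)+C_F\|f\|^2+\varepsilon_j^2$. Then $\Lambda$ bounds $J_j(v)-J_j(u_{\mathcal T})$. Define $\widehat D_y$ as above, with $k=j$ and $\varepsilon=\varepsilon_j$ (or $\varepsilon=0$ under (BOX)), and define $\Phi_c$ on $\mathcal S_j$ as in (10).

For $w\in\mathcal X_{\mathcal T}$, let $\mathsf Iw\in\mathcal S_j$ take at each $y\in\mathcal N_j$ the mean of $w$ over one fixed adjacent cell. Put

$$
\mathsf Pw:=w-\mathsf Iw-\sum_{Q\in\widehat{\mathcal T}_j}(w-\mathsf Iw)_Q\,\beta_Q.
$$

This is a projection onto $\mathcal Z:=\{w\in\mathc X_{\mathcal T}:w_Q=0\text{ for all }Q\in\widehat{\mathcal T}_j\}$. It is bounded in $|||\cdot|||$ by (4) and the standard estimates for $\mathsf I$.

**Algorithm 4** (solver step). Return $v^+:=v+\frac13(w_1+w_2+w_3)$, where

- (i) $w_1:=\mathsf B_jv-v$;
- (ii) $w_2:=\mathrm{MG}_j(\Phi_c,0,\varepsilon,\Lambda)$;
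- (iii) $w_3$ minimizes $\frac12|||w|||^2-\rho(w)$ over the multiples of $\mathsf P\mathsf C\mathsf P^\ast\rho$.

### 3.4. A posteriori error estimator

Let $\lambda_j(v)$ equal $[\langle f,\beta_Q\rangle-a(v,\beta_Q)]/|Q|$ on $Q\in\mathcal Q_j$, and zero elsewhere. With $h_T:=|T|^{1/d}$, define

$$
\eta_{\mathcal T}(T,v)^2:=h_T^2\|f+\operatorname{div}(\boldsymbol A\nabla v)-\lambda_j(v)\|_{L^2(T)}^2+h_T\|[\![\boldsymbol A\nabla v\cdot\boldsymbol n]\!]\|_{L^2(\partial T\cap\Omega)}^2.
$$

For $\mathcal U\subseteq\mathcal T$, let $\eta_{\mathcal T}(\mathcal U,v)^2$ be the sum over $T\in\mathcal U$, and let $\eta_{\mathcal T}(v):=\eta_{\mathcal T}(\mathcal T,v)$. The estimator does not involve $B$.

### 3.5. Adaptive algorithm

**Algorithm 5.** **Input:** $0<\theta<1$, $C_{\rm sw}\ge1$, and $L$. Start with $j:=0$, $\mathcal T:=\widehat{\mathcal T}_{r_0}$, and $v:=0$.

**Loop:**

- (i) Replace $v$ by $v^+$ from Algorithm 4 until a step decreases $J_j$ by at most $\varepsilon_j^2$.
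- (ii) Compute $\eta_{\mathcal T}(T,v)$ for all $T\in\mathcal T$.
- (iii) If $\eta_{\mathcal T}(v)>C_{\rm sw}\varepsilon_j$, determine $\mathcal M\subseteq\mathcal T$ of at most twice the minimal cardinality with $\theta\,\eta_{\mathcal T}(v)^2\le\eta_{\mathcal T}(\mathcal M,v)^2$, and refine $\mathcal M$.
- (iv) Otherwise, set $(\mathcal T^{(j)},v_j):=(\mathcal T,v)$. Replace $\mathcal T$ by $\mathcal T\oplus\widehat{\mathcal T}_{j+1+r_0}$, $v$ by $\mathsf B_{j+1}v$, and $j$ by $j+1$.

**Output:** Meshes $\mathcal T^{(j)}$ and approximations $v_j$.

The marking in step (iii) has linear cost; see [Ste07].

### 3.6. Main results

**Theorem 6.** *Suppose (ELL). There is $L_0$, depending only on $\Omega$, $\mathcal T_0$, and the ellipticity bounds, such that the following holds for every $L=2^r\ge L_0$ and every $k\in\mathbb N_0$. Let $\Phi$ be as in (7), and let $\Delta:=\Phi(v)-\min\Phi<\infty$.*

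*(i) If $\Phi$ is of box type, Algorithm 3 returns $v^{\rm out}$ with*

$$
\Phi(v^{\rm out})-\min\Phi\le\Delta/2
$$

*in $\mathcal O(2^{kd})$ operations.*

*(ii) For general $B_z$ and $\Delta\le\Lambda$, it returns $v^{\rm out}$ with $\Phi(v^{\rm out})\le\Phi(v)$ and*

$$
\Phi(v^{\rm out})-\min\Phi\le\max\{\Delta/2,\varepsilon^2\}
$$

*in $\mathcal O\big(2^{kd}[1+k+\log(\Lambda/\varepsilon^2)]\big)$ operations.*

*The cost constants depend on $L$, but not on $k$, $F$, or the $B_z$.*

To state the second result, let

$$
\|u\|_{\mathbb A_s}:=\sup_{N\in\mathbb N_0}(N+1)^s\min_{\substack{\mathcal T\in\mathbb T\\ \#\mathcal T-\#\mathcal T_0\le N}}\ \min_{w\in\mathcal X_{\mathcal T}}|||u-w|||.
$$

This quantity measures only the approximability of $u$. Let $\mathrm{work}_j$ be the total number of operations of Algorithm 5 until $v_j$ is available.

**Theorem 7.** *Suppose (ELL), (CVX), and (RHS). Let $L\ge L_0$, let $\theta$ be sufficiently small, and then let $C_{\rm sw}$ be sufficiently large. Then Algorithm 5 produces $v_j$ for every $j\in\mathbb N_0$, and*

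$$
|||u-v_j|||^2+|J(u)-J_j(v_j)|\lesssim\varepsilon_j^2. \tag{12}
$$

*Moreover, for all $0<s\le1/d$,*

$$
\#\mathcal T^{(j)}\lesssim\Big(\frac M{\varepsilon_j}\Big)^d+\Big(\frac{\|u\|_{\mathbb A_s}}{\varepsilon_j}\Big)^{1/s},\qquad
\mathrm{work}_j\lesssim\omega_j\Big(\frac M{\varepsilon_j}\Big)^d+\Big(\frac{\|u\|_{\mathbb A_s}}{\varepsilon_j}\Big)^{1/s}, \tag{13}
$$

*where $\omega_j=1$ under (BOX) and $\omega_j=j+1$ otherwise. In particular, if (BOX) holds or $s<1/d$, then*

$$
|||u-v_j|||\le C_{\rm opt}\,(M+\|u\|_{\mathbb A_s})\,\mathrm{work}_j^{-s}. \tag{14}
$$

*The thresholds for the parameters depend only on $\Omega$, $\mathcal T_0$, and $\boldsymbol A$. The constants depend in addition on the parameters, and $C_{\rm opt}$ also on $s$. None of them depends on $B$, $f$, or $\psi$.*

**Remark 8.** The rate $1/d$ is the generic limit for piecewise affine elements. For obstacle problems, $v_j$ satisfies the constraint in the mean over each $Q\in\mathcal Q_j$, but not necessarily pointwise.

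## 4. Proofs

### 4.1. Two-level estimate

In this subsection, hidden constants are independent of $L$.

**Lemma 9.** *Let $\Delta:=\Phi(v)-\min\Phi\ge\varepsilon^2$. If $\Phi$ is not of box type, suppose also $\Delta\le\Lambda$. Put*

$$
g_s:=\Phi(v)-\Phi(\mathsf S^{L^2}v),\qquad g_c:=-\min\Phi_c.
$$

*Then $g_s+g_c\ge c_0L^{1-d}\Delta$, where $c_0>0$ depends only on $\Omega$, $\mathcal T_0$, and the ellipticity bounds.*

*Proof.* Let $v+e$ be the minimizer of $\Phi$, and put $h:=h_k$ and $H:=Lh$. By (2) and (8),

$$
|||e|||^2\le2\Delta,\qquad\rho(e)-\sum_zD_z(e(z))\ge\Delta. \tag{15}
$$

*Step 1: splitting the error.* For $y\in\mathcal N_{k-r}$, consider the values $e(z)$ with $\varphi_y(z)>0$. If all of them are $\ge\tau$, or all are $\le-\tau$, let $t(y)$ be the one of least modulus. Otherwise, let $t(y):=0$. This defines $t\in\mathcal S_{k-r}$. Put $w:=e-t$.

Whenever $\varphi_y(z)>0$, we have $t(y)=\kappa_{yz}e(z)$ for some $\kappa_{yz}\in[0,1]$. Hence $w(z)=(1-\kappa_z)e(z)$, where $\kappa_z:=\sum_y\varphi_y(z)\kappa_{yz}\in[0,1]$. Since $D_z$ is convex and $D_z(0)=0$,

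$$
\sum_y\widetilde D_y(t(y))+\sum_zD_z(w(z))\le\sum_z[\kappa_z+(1-\kappa_z)]D_z(e(z))=\sum_zD_z(e(z)). \tag{16}
$$

*Step 2: stability.* We claim that

$$
|||t|||^2+|||w|||^2+L^{-2}\|w\|_k^2\lesssim L^{d-1}\Delta. \tag{17}
$$

Note that $L^{-2}\|w\|_k^2\simeq H^{-2}\|w\|^2$. If $k<r$, then $t=0$ and $H\ge1$, so the Friedrichs inequality proves (17).

Let $k\ge r$, and let $\omega_y$ be the patch of a coarse vertex $y$. By construction,

$$
|t(y)-e(x)|\le\operatorname{osc}_{\omega_y}e+\tau\quad\text{for }x\in\omega_y.
$$

This also holds for $y\in\Gamma$, where $t(y)=e(y)=0$. The segment from $y$ to $x$ meets $\lesssim L$ fine elements $T$. On each of them, $e$ varies by $\lesssim h^{1-d/2}\|\nabla e\|_{L^2(T)}$. The Cauchy–Schwarz inequality gives

$$
(\operatorname{osc}_{\omega_y}e)^2\lesssim L\,h^{2-d}\|\nabla e\|_{L^2(\omega_y)}^2.
$$

On a coarse element, both $|w|$ and $H|\nabla t|$ are $\lesssim\max_y\operatorname{osc}_{\omega_y}e+\tau$, where $y$ ranges over its vertices. Thus

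$$
|||t|||^2+H^{-2}\|w\|^2\lesssim H^{d-2}Lh^{2-d}|||e|||^2+H^{-2}\tau^2\lesssim L^{d-1}\Delta+\varepsilon^2.
$$

Together with $w=e-t$ and $\varepsilon^2\le\Delta$, this proves (17).

*Step 3: coarse gain.* Let $0<\sigma\le1/2$. We claim that

$$
\widehat D_y(\sigma t(y))\le\sigma\widetilde D_y(t(y)). \tag{18}
$$

This is clear for box type or if $t(y)=0$. Otherwise $\tau\le|t(y)|\le2^K\tau$, so there is a knot $t'$ between $t(y)/2$ and $t(y)$. Convexity gives

$$
\widehat D_y(\sigma t(y))\le\frac{\sigma t(y)}{t'}\widetilde D_y(t')\le\sigma\widetilde D_y(t(y)).
$$

Consequently,

$$
g_c\ge-\Phi_c(\sigma t)\ge\sigma\Big[\rho(t)-\sum_y\widetilde D_y(t(y))\Big]-\frac{\sigma^2}2|||t|||^2.
$$

*Step 4: smoothing gain.* The function $\mathsf Sv$ minimizes $\Phi+\frac12\|\cdot-v\|_k^2-\frac12|||\cdot-v|||^2$. This functional majorizes $\Phi$ and is strongly convex with modulus $1$ in $\|\cdot\|_k$. Hence, for all $x\in\mathcal S_k$,

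$$
\Phi(\mathsf Sv)+\tfrac12\|\mathsf Sv-x\|_k^2\le\Phi(x)+\tfrac12\|v-x\|_k^2.
$$

In particular, $\Phi(\mathsf Sv)\le\Phi(v)$. Summing over $L^2$ steps gives $\Phi(\mathsf S^{L^2}v)\le\Phi(x)+\|v-x\|_k^2/(2L^2)$. With $x=v+\sigma w$ and (8),

$$
g_s\ge\sigma\Big[\rho(w)-\sum_zD_z(w(z))\Big]-\frac{\sigma^2}2\big(|||w|||^2+L^{-2}\|w\|_k^2\big).
$$

Adding the two gains and using (15)–(17), we obtain $g_s+g_c\ge\sigma\Delta-C\sigma^2L^{d-1}\Delta$ with some $C\ge1$. Choose $\sigma:=L^{1-d}/(2C)$. ∎

### 4.2. Proof of Theorem 6

Set $L_0:=16/c_0$ and argue by induction on $k$, with $\varepsilon=0$ for box type.

Consider one pass through steps (i)–(iii), with current error $\Delta$. By (11), $g_c\le\Delta$, so the bound $\Lambda$ remains valid for the recursive call. The induction hypothesis gives

$$
-\Phi_c(t)\ge\max\{0,\ g_c/2-L^{-d}\varepsilon^2\}.
$$

For $k<r$, this is trivial. By convexity and (11), the pass decreases $\Phi$ by at least $\frac12(g_s-\Phi_c(t))\ge0$. If $\Delta\ge\varepsilon^2$, Lemma 9 bounds this decrease from below by

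$$
\Big(\frac{c_0L}4-\frac12\Big)L^{-d}\Delta\ge3L^{-d}\Delta.
$$

Since $(1-3L^{-d})^{L^d/4}\le e^{-3/4}<1/2$, the error bounds follow.

We now count operations. At recursion depth $i$, there are $(L^d/4)^i$ calls, each with $\lesssim2^{kd}L^{-id}$ unknowns. For box type, each call needs a number of operations per unknown that depends only on $L$, apart from its recursive calls. The total is $\lesssim2^{kd}\sum_i4^{-i}$.

In general, the tables at depth $i$ have

$$
K_i\lesssim1+k+\log(\Lambda/\varepsilon^2)+i\log L
$$

entries. For a tabulated function, a proximal evaluation is linear in the table size. So is the evaluation at all new knots, by merging sorted lists. The total is therefore $\lesssim2^{kd}\sum_i4^{-i}K_i$, which is the asserted bound. ∎

### 4.3. Contraction on adaptive meshes

**Proposition 10.** *Let $L\ge L_0$ and $\Delta:=J_j(v)-J_j(u_{\mathcal T})$. There is $0<c_1\le1$, depending only on $\Omega$, $\mathcal T_0$, and $\boldsymbol A$, such that Algorithm 4 satisfies*

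$$
J_j(v)-J_j(v^+)\ge\max\{0,\ c_1\Delta-\varepsilon_j^2\}.
$$

*Under (BOX), the term $\varepsilon_j^2$ can be omitted. If $\Lambda\lesssim M^2$, the cost is $\lesssim\#\mathcal T+\omega_j2^{jd}$.*

*Proof.* Let $\varepsilon\in\{0,\varepsilon_j\}$ be the tolerance used, and define

$$
g_1:=J_j(v)-J_j(\mathsf B_jv),\qquad g_2:=-\min\Phi_c,\qquad g_3:=\max_{w\in\mathcal Z}\big[\rho(w)-\tfrac12|||w|||^2\big].
$$

*Step 1: the three corrections.* The correction $w_1$ decreases $J_j$ by $g_1$. For $t\in\mathcal S_j$, the mean $t_Q$ is the average of the $d+1$ vertex values. Hence (11) holds with $J_j$ in place of $\Phi$. By Theorem 6, $w_2$ decreases $J_j$ by at least $\max\{0,g_2/2-\varepsilon^2\}$.

For $w_3$, put $\ell:=\mathsf P^\ast\rho$ and $\xi:=\mathsf P\mathsf C\ell\in\mathcal Z$. Then $\rho(\xi)\simeq\|\ell\|_\ast^2$ and $|||\xi|||\lesssim\|\ell\|_\ast$. Since $\ell=\rho$ on $\mathcal Z$, we have $2g_3\le\|\ell\|_\ast^2$. Corrections in $\mathcal Z$ do not change the nonlinear term, so $w_3$ decreases $J_j$ by $\gtrsim g_3$.

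By convexity, it now suffices to prove $g_1+g_2+g_3\gtrsim\Delta$ when $\Delta\ge\varepsilon^2$.

*Step 2: splitting the error.* Let $e:=u_{\mathcal T}-v$. Define $t\in\mathcal S_j$ as in Step 1 of Lemma 9, using at $y$ the values $e_Q$ with $y\in Q\in\widehat{\mathcal T}_j$. Put

$$
c_Q:=e_Q-t_Q,\qquad w:=\sum_Qc_Q\beta_Q,\qquad\zeta:=e-t-w\in\mathcal Z.
$$

The proof of (16), with weights $1/(d+1)$, gives

$$
\sum_y\widetilde D_y(t(y))+\sum_{Q\in\mathcal Q_j}D_Q(c_Q)\le\sum_{Q\in\mathcal Q_j}D_Q(e_Q).
$$

For $y\in Q$, we have $|t(y)-e_Q|\lesssim h_j^{1-d/2}\|\nabla e\|_{L^2(\omega_y)}+\tau$. This follows from the Poincaré inequality on the patch, or from the Friedrichs inequality if $y\in\Gamma$. With (4),

$$
|||t|||^2+|||w|||^2+|||\zeta|||^2\lesssim|||e|||^2+\varepsilon^2\lesssim\Delta.
$$

Test the three gains with $\sigma w$, $\sigma t$, and $\sigma\zeta$. The analogues of (15) and (18) give $g_1+g_2+g_3\ge\sigma\Delta-C\sigma^2\Delta$. A fixed small $\sigma$ proves the claim.

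*Step 3: cost.* If $\Lambda\lesssim M^2=4^j\varepsilon_j^2$, the tables have $\lesssim j+1$ entries. Theorem 6 bounds the cost of $w_2$. All other operations are linear in $\#\mathcal T$. ∎

### 4.4. Axioms of adaptivity

Fix $j$. Let $\mathcal T$ refine $\widehat{\mathcal T}_{j+r_0}$, let $\mathcal T'$ refine $\mathcal T$, and let $v\in\mathcal X_{\mathcal T}$ and $v'\in\mathcal X_{\mathcal T'}$.

**Proposition 11.** *The following properties hold, with constants depending only on $\Omega$, $\mathcal T_0$, and $\boldsymbol A$.*

- **(A1) stability:** $|\eta_{\mathcal T'}(\mathcal U,v')-\eta_{\mathcal T}(\mathcal U,v)|\lesssim|||v'-v|||$ for $\mathcal U\subseteq\mathcal T\cap\mathcal T'$.
- **(A2) reduction:** $\eta_{\mathcal T'}(\mathcal T'\setminus\mathcal T,v)^2\le2^{-1/d}\eta_{\mathcal T}(\mathcal T\setminus\mathcal T',v)^2$.
- **(A3) reliability:** $\delta_j(u_{\mathcal T})\lesssim\eta_{\mathcal T}(u_{\mathcal T})^2$.
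- **(A4) discrete reliability:** $|||u_{\mathcal T'}-u_{\mathcal T}|||\lesssim\eta_{\mathcal T}(\mathcal T\setminus\mathcal T',u_{\mathcal T})$.
- **(A5) quasi-optimality:** $\eta_{\mathcal T}(u_{\mathcal T})\lesssim|||u-u_{\mathcal T}|||+\varepsilon_j\lesssim\min_{w\in\mathcal X_{\mathcal T}}|||u-w|||+\varepsilon_j$.

*Proof.* Scaling gives

$$
h_j\|\lambda_j(w)-\lambda_j(w')\|\lesssim|||w-w'|||\quad\text{for }w,w'\in H^1_0(\Omega). \tag{19}
$$

Since $h_T\lesssim h_j$, (A1) and (A2) follow as for linear problems [CKNS08].

The map from $\mathcal X_{\mathcal T}$ to the cell means is onto. Hence there is a piecewise constant $\mu$, with $\mu|_Q\in b((u_{\mathcal T}-\psi)_Q)$ on $Q\in\mathcal Q_j$ and $\mu=0$ elsewhere, such that the residual

$$
\mathcal R(w):=\langle f-\mu,w\rangle-a(u_{\mathcal T},w)
$$

vanishes on $\mathcal X_{\mathcal T}$. Testing with $\beta_Q$ shows $\mu=\lambda_j(u_{\mathcal T})$. By convexity, for all $e\in H^1_0(\Omega)$,

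$$
J_j(u_{\mathcal T})-J_j(u_{\mathcal T}+e)\le\mathcal R(e)-\tfrac12|||e|||^2.
$$

The standard residual bounds [Ste07, CKNS08] give $\mathcal R(e)\lesssim\eta_{\mathcal T}(u_{\mathcal T})|||e|||$. If $e\in\mathcal X_{\mathcal T'}$, only the elements of $\mathcal T\setminus\mathcal T'$ contribute. This proves (A3) and (A4).

For (A5), regard $u$ as the solution of the linear problem with load $f-\lambda$. For any $v\in\mathcal X_{\mathcal T}$, the standard efficiency estimate bounds the corresponding residual estimator by $|||u-v|||$ plus oscillations. These oscillations are

$$
\lesssim h_j(\|f-\lambda\|+|||v|||)\lesssim\varepsilon_j+|||u-v|||.
$$

Moreover, $\|\lambda_j(u)\|\lesssim\|\lambda\|$. So (19) gives $h_j\|\lambda-\lambda_j(v)\|\lesssim\varepsilon_j+|||u-v|||$. This proves the first inequality.

For the second, let $\Pi$ be the Scott–Zhang projection onto $\mathcal X_{\mathcal T}$, and put $w:=\Pi u+\sum_Q(u-\Pi u)_Q\beta_Q$. By (4),

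$$
|||u-w|||+h_j^{-1}\|u-w\|\lesssim\min_{w'\in\mathcal X_{\mathcal T}}|||u-w'|||.
$$

Since $w$ and $u$ have the same cell means,

$$
\delta_j(u_{\mathcal T})\le\delta_j(w)=\delta_j(u)+\tfrac12|||w-u|||^2-\langle\lambda,w-u\rangle.
$$

Proposition 1 and (3) conclude the proof. ∎

### 4.5. Proof of Theorem 7

Call the part of Algorithm 5 with fixed $j$ a *phase*. The constants $C_1$, $C_2$, $C_3$ below depend only on $\Omega$, $\mathcal T_0$, and $\boldsymbol A$.

**Step 1: inexact solutions.** Within a phase, $J_j(v)$ is finite and nonincreasing. Hence step (i) terminates. Afterwards, Proposition 10 gives

$$
J_j(v)-J_j(u_{\mathcal T})\le2\varepsilon_j^2/c_1. \tag{20}
$$

By (2) and (A1),

$$
|\eta_{\mathcal T}(\mathcal U,v)-\eta_{\mathcal T}(\mathcal U,u_{\mathcal T})|\le C_1\varepsilon_j\quad\text{for all }\mathcal U\subseteq\mathcal T.
$$

Require $C_{\rm sw}\ge8C_1\theta^{-1/2}$. Whenever step (iii) is executed, the triangle inequality then gives $\eta_{\mathcal T}(u_{\mathcal T})\ge\frac78C_{\rm sw}\varepsilon_j$ and, for all $\mathcal U\subseteq\mathcal T$,

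$$
\begin{aligned}
\theta\,\eta_{\mathcal T}(v)^2\le\eta_{\mathcal T}(\mathcal U,v)^2&\implies\tfrac\theta2\,\eta_{\mathcal T}(u_{\mathcal T})^2\le\eta_{\mathcal T}(\mathcal U,u_{\mathcal T})^2,\\
4\theta\,\eta_{\mathcal T}(u_{\mathcal T})^2\le\eta_{\mathcal T}(\mathcal U,u_{\mathcal T})^2&\implies\theta\,\eta_{\mathcal T}(v)^2\le\eta_{\mathcal T}(\mathcal U,v)^2.
\end{aligned} \tag{21}
$$

**Step 2: accuracy.** If phase $j$ ends, then (20), (A3), and the test in step (iv) give

$$
\delta_j(v_j)\lesssim(1+C_{\rm sw}^2)\,\varepsilon_j^2.
$$

With (5), this proves (12). By Lemma 2, the next phase starts with

$$
\delta_{j+1}(v)\lesssim\varepsilon_{j+1}^2. \tag{22}
$$

The constant does not depend on earlier phases. For the first phase, $\delta_0(0)\le C_F\|f\|^2\lesssim\varepsilon_0^2$.

Proposition 1 with $j=0$ also gives $J(u)\lesssim M^2$. Hence $\Lambda\lesssim M^2$ in every solver step.

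**Step 3: each phase has boundedly many steps.** Let $u_i$ and $\eta_i$ be the exact discrete solutions and their estimators on the successive meshes of phase $j$. By (22), (5), and (A5),

$$
\delta_j(u_0)+\eta_0^2\lesssim\varepsilon_j^2.
$$

Properties (A1) and (A2) and the first line of (21) give the usual estimator reduction

$$
\eta_{i+1}^2\le q\,\eta_i^2+C\,|||u_{i+1}-u_i|||^2,\qquad q=q(\theta)<1.
$$

By (2), $\sum_i|||u_{i+1}-u_i|||^2\le2\delta_j(u_0)$. Therefore $\sum_i\eta_i^2\lesssim\varepsilon_j^2$. Every execution of step (iii) has $\eta_i\ge\frac78C_{\rm sw}\varepsilon_j$. So the number of meshes in a phase is bounded independently of $j$, and in particular the phase ends.

On each mesh, every solver step except the last decreases $J_j$ by more than $\varepsilon_j^2$. By (22), the number of solver steps per phase is bounded as well.

**Step 4: cardinality of the marked sets.** By the definition of $\|u\|_{\mathbb A_s}$, there is $\mathcal T_\star\in\mathbb T$ with

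$$
\min_{w\in\mathcal X_{\mathcal T_\star}}|||u-w|||\le\varepsilon_j,\qquad\#\mathcal T_\star-\#\mathcal T_0\le N_j:=(\|u\|_{\mathbb A_s}/\varepsilon_j)^{1/s}.
$$

Consider an execution of step (iii) on $\mathcal T$. Put $\mathcal T':=\mathcal T\oplus\mathcal T_\star$ and $\mathcal U:=\mathcal T\setminus\mathcal T'$. The overlay estimate gives $\#\mathcal U\le N_j$. By (A5), $\eta_{\mathcal T'}(u_{\mathcal T'})^2\le C_2\varepsilon_j^2$. With (A1) and (A4),

$$
\eta_{\mathcal T}(u_{\mathcal T})^2\le2C_2\varepsilon_j^2+C_3\,\eta_{\mathcal T}(\mathcal U,u_{\mathcal T})^2.
$$

Require $\theta\le1/(8C_3)$ and $(\frac78C_{\rm sw})^2\ge4C_2$. Then $\mathcal U$ satisfies the premise in the second line of (21). It is thus admissible in step (iii), and $\#\mathcal M\le2N_j$.

**Step 5: complexity.** The overlay in step (iv) of phase $i$ can be realized by marking $\lesssim2^{id}$ elements. By Steps 3 and 4 and the closure estimate, every mesh of phase $j$ satisfies

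$$
\#\mathcal T\lesssim\sum_{i\le j}(2^{id}+N_i)\lesssim2^{jd}+N_j.
$$

By Step 3 and Proposition 10, phase $j$ costs $\lesssim\omega_j2^{jd}+N_j$ operations. A second geometric summation and $2^j=M/\varepsilon_j$ prove (13).

Finally, $\omega_j2^{jd}\lesssim2^{j/s}$ if (BOX) holds or $s<1/d$. Together with (12), this proves (14). ∎

## 5. Examples

**Example 12** (uniformity in the nonlinearity). Let $\Omega$ be convex and $\boldsymbol A$ Lipschitz continuous. Then (3) gives $\|u\|_{H^2}\lesssim M$, and hence $\|u\|_{\mathbb A_{1/d}}\lesssim M$. Algorithm 5 reaches the accuracy $\epsilon M$, for $0<\epsilon\le1/2$, in $\mathcal O(\epsilon^{-d})$ operations for one-sided and two-sided obstacle problems.

It needs $\mathcal O(\epsilon^{-d}|\log\epsilon|)$ operations for each of

$$
b(t)=\kappa\sinh t,\qquad b(t)=\kappa\,|t|^{p}\operatorname{sign}t\quad(p>0),\qquad b(t)=\kappa\operatorname{sign}t.
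$$

The constant is the same for all $\kappa>0$ and all $p$. Thus supercritical, non-Lipschitz, and singularly perturbed problems are covered together.

**Example 13** (a goal functional without a dual problem). By (12), the energy $J(u)$ is computed at twice the rate of the solution. This also benefits linear goals for the obstacle problem $u\ge\psi$, whose solution map is not differentiable in general.

Let $g\in L^2(\Omega)$. Let $u_\sigma$ and $m(\sigma)$ be the solution and the minimal energy for the load $f+\sigma g$. Then $m'(\sigma)=-\langle g,u_\sigma\rangle$. Since $u_\sigma$ is the smallest supersolution above $\psi$, it is pointwise convex in $\sigma$. Splitting $g$ into its positive and negative parts shows that $m'$ is a difference of convex functions. It therefore has a second-order expansion at almost every $\sigma$. At such a point,

$$
\langle g,u_\sigma\rangle=\frac{m(\sigma-\tau)-m(\sigma+\tau)}{2\tau}+\mathcal O(\tau^2).
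$$

Compute both energies by Algorithm 5 up to $\mathcal O(\epsilon^2)$, and take $\tau=\epsilon^{2/3}$. The goal error is then $\mathcal O(\epsilon^{4/3})$. If $\|u_\sigma\|_{\mathbb A_s}$ is locally bounded in $\sigma$ for some $s\le 1/d$, the goal thus converges at rate $4s/3$ with respect to the total cost, for almost every load level. We do not claim that this goal rate is sharp.
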